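\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{exam}{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ff}{{\mathcal F}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\Ww}{{\mathcal W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Sub-ballistic transport in quasicrystals]{Sub-ballistic transport and spectral approximation for quasicrystals in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A geometric condition is given under which a finite range Hamiltonian, in any dimension, propagates inside a cone $|x|\lesssim |t|^\beta$ with $\beta<1$. The estimate holds in operator norm, at all energies and without time averaging. The condition is verified, at every nonzero coupling, for non-separable Sturmian models on $\Z^d$ and on the triangular lattice. It is also verified for fully symmetric nearest neighbor Hamiltonians on the Penrose and Ammann--Beenker tilings, arbitrarily close to the adjacency operator. For all these models the patches of radius $L$ determine the spectrum up to $O(L^{-1/\beta})$, which is better than the general Lipschitz rate.
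\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\noindent How fast does a quantum particle cross a quasicrystal, and how much of the quasicrystal must be known in order to locate its spectrum? Both questions depend on the cost of cutting off a wave function. In this work that cost is shown to be smaller than in a crystal, by a power of the length scale, for a class of quasicrystals of arbitrary dimension.

Transport is ballistic in periodic media \cite{AK98}. It is still ballistic at high energy for suitable smooth quasiperiodic potentials in the plane \cite{KLSS17}. In a quasicrystal, numerical studies going back to \cite{PSB92} indicate a spreading like $t^\beta$ with $\beta<1$, and such exponents are the input of the transport theory of Schulz-Baldes and Bellissard \cite{SB98}. Rigorous bounds of this type have relied on transfer matrices. For the Fibonacci Hamiltonian, Damanik and Tcheremchantsev \cite{DT07} proved them at large coupling; see \cite{DGLQ15} for other Sturmian potentials. Damanik, Gorodetski and Yessen \cite{DGY16} expressed the Fibonacci exponent through the trace map at all couplings, and the corresponding Lieb--Robinson bound is proved in \cite{DLLY16}. These results pass to separable operators on $\Z^d$. To the author's knowledge, no bound with $\beta<1$ was available for a weakly coupled non-separable quasicrystal in dimension $d\geq2$.

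Concerning the second question, Beckus and Bellissard \cite{BB16} characterized the continuity of the spectrum of a field of self-adjoint operators and gave criteria for its H\"older continuity. For aperiodic Hamiltonians it was then shown that operators with the same patches of radius $L$ have spectra at distance $O(1/L)$ \cite{BBC19,BT25}; see also \cite{HMT24}. This rate is optimal in general \cite{BBT25}.

\subsection{An Example: the Penrose Tiling}
\label{ssect-example}

Let $\Gamma\subset\C$ be the vertex set of a Penrose rhombus tiling with edges $\pm\zeta^j$, where $\zeta=e^{2\pi i/5}$. Each vertex $x$ has an internal coordinate $x^\perp$, which lies in one of four regular pentagons centered at $0$ \cite{dB81}. The symmetry axes cut each pentagon into ten sectors. For a generic tiling, the sector of $x$ is recorded by the five signs $\sigma_j(x)=\sgn\im(\zeta^{-2j}x^\perp)$. Given $\rho>0$, let $H_\rho$ act on $\ell^2(\Gamma)$ with matrix elements
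\begin{equation}
\label{eq-penrose}
H_\rho(x,y)=\prod_{j=0}^4\rho^{\,(\sigma_j(x)-\sigma_j(y))\,\sgn\im(\zeta^{-j}(y-x))}
\end{equation}
on the edges of the tiling, and zero elsewhere. This rule has the full decagonal symmetry and produces finitely many hopping values. The operator $H_1$ is the adjacency operator. It will be proved that, for every $\rho\neq1$, all transport exponents of $H_\rho$ are bounded by some $\beta<1$.

\subsection{Main Results}

The first assumption fixes the setting.

\begin{itemize}
\item[H1)] $\Gamma\subset\R^d$ is locally finite, $H$ is bounded and self-adjoint on $\ell^2(\Gamma)$, and $H(x,y)=0$ if $|x-y|>1$.
\end{itemize}

\noindent Let $U(t)=e^{-itH}$ and let $X_1,\dots,X_d$ be the position operators. For $A\subset\R^d$, let $1_A$ be the projection onto $\ell^2(\Gamma\cap A)$. If $B=B(z,r)$ is a ball, the compression $H_B$ of $H$ to $\ell^2(\Gamma\cap B)$ is called a {\em patch} of radius $r$.

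\begin{defini}
Let $\Pi$ be an oriented hyperplane, let $R$ be the reflection in $\Pi$, and let $\sgn(x)=\pm1$ indicate the side of a point $x\notin\Pi$. Let $B$ be a ball centered on $\Pi$ such that $R$ preserves $\Gamma\cap B$, and let $0\leq q<1$. Then $\Pi$ is called a $q$-twisted mirror in $B$ if $H_B$ commutes with the operator
$$
S\psi(x)=\begin{cases}q\,\psi(Rx)+\sqrt{1-q^2}\,\sgn(x)\,\psi(x)&\text{if }x\notin\Pi,\\ \psi(x)&\text{if }x\in\Pi.\end{cases}
$$
\end{defini}

\noindent The excluded value $q=1$ would be an ordinary reflection symmetry. The second assumption says that straight trajectories meet twisted mirrors at every scale.

\begin{itemize}
\item[H2)] There are $q<1$, $\kappa\in(0,1)$ and $\ell_0$ with the following property. Every segment of length $\ell\geq\ell_0$ contains a point $z$ through which passes a $q$-twisted mirror in $B(z,\kappa\ell)$, whose angle with the segment has sine at least $\kappa$.
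\end{itemize}

\begin{theo}
\label{th-transport}
Let [H1--H2] hold and set $\langle t\rangle=\max\{1,|t|\}$. There are $\beta\in(0,1)$ and $C$ such that, for all $t\in\R$ and all $A,A'\subset\R^d$,
$$
\|1_{A'}U(t)1_A\|\leq C\exp\Big(-\frac{\dist(A,A')}{2\langle t\rangle^\beta}\Big),
\qquad
\|U(t)^*X_jU(t)-X_j\|\leq C\langle t\rangle^\beta .
$$
\end{theo}

\noindent In particular, the $p$-th moment of the position of any finitely supported initial state is $O(|t|^{p\beta})$. The asymptotic velocity vanishes, and so does its mean square, the Drude weight. The same exponent governs the approximation of the spectrum. Here $d_H$ denotes the Hausdorff metric.

\begin{theo}
\label{th-spectrum}
Let $H$ satisfy [H1--H2]. There is a constant $C$ such that the following holds for all $L\geq8\sqrt d$.
\begin{itemize}
\item[(i)] For each $E\in\sigma(H)$ there is a unit vector $\psi$, supported in a ball of radius $L$, with $\|(H-E)\psi\|\leq CL^{-1/\beta}$.
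\item[(ii)] If $H'$ satisfies [H1] and has, up to translations, the same patches of radius $L$ as $H$, then $d_H(\sigma(H),\sigma(H'))\leq CL^{-1/\beta}$.
\end{itemize}
\end{theo}

\noindent Thus, in the usual metric on hulls, the spectrum is H\"older continuous at $H$ with an exponent larger than one.

Two families of lattice models satisfy [H2]. Let $\alpha\in(0,1)$ be an irrational number with bounded partial quotients, such as the inverse of the golden ratio. The first family consists of Schr\"odinger operators on $\Z^d$. Let $\Delta$ be the adjacency operator and let $\chi$ be the characteristic function of $[-\frac\alpha2,\frac\alpha2)+\Z$. For $\theta\in\R^d$ and an arbitrary function $W:\{0,1\}^d\to\R$, set
\begin{equation}
\label{eq-potential}
H=\Delta+\lambda\sum_{j=1}^d\chi(\theta_j+\alpha x_j)+W\big(\chi(\theta_1+\tfrac12+\alpha x_1),\dots,\chi(\theta_d+\tfrac12+\alpha x_d)\big).
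\end{equation}
The last term couples the coordinates, and it may be much larger than $\lambda$.

The second family describes an incommensurate network of domain walls. Either $\Gamma=\Z^d$ and $\Rr=\{e_i\}\cup\{e_i\pm e_j\,;\,i<j\}$, or $\Gamma$ is the triangular lattice with unit bonds and $\Rr$ consists of three vectors $a$, normal to the three bond directions, with $a\cdot\Gamma=\Z$. A {\em wall} is a hyperplane $\{a\cdot x=n\}$ with $a\in\Rr$ and $n\in\Z$. Let $\theta$ satisfy $a\cdot\theta\notin\Z+\alpha\Z$ for all $a\in\Rr$, and let $N(x,y)$ be the number of walls separating $\theta+\alpha x$ from $\theta+\alpha y$. Set
\begin{equation}
\label{eq-network}
H(x,y)=\rho^{N(x,y)}\quad\text{if }|x-y|=1,\qquad H(x,y)=0\quad\text{otherwise}.
\end{equation}

\begin{theo}
\label{th-lattice}
The operators \eqref{eq-potential} with $\lambda\neq0$ and the operators \eqref{eq-network} with $0<\rho\neq1$ satisfy [H1--H2]. Moreover, let $H^{(N)}$ be the periodic operator obtained from \eqref{eq-potential} on replacing $\alpha$, also in the definition of $\chi$, by a convergent with denominator $N$. Then $d_H(\sigma(H),\sigma(H^{(N)}))\leq CN^{-1/\beta}$.
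\end{theo}

\noindent The last result concerns the two classical tilings with non-crystallographic symmetry. A real symmetric operator on such a tiling is called a {\em symmetric nearest neighbor Hamiltonian} if its entries are carried by the vertices and edges, and are given by a local rule invariant under translations and under the dihedral point group. Examples are the adjacency operator and the graph Laplacian, with or without a potential depending on the vertex type. Regular tilings, which have full measure, and the octagonal analogue of \eqref{eq-penrose} are defined in Section~\ref{ssect-tilings}.

\begin{theo}
\label{th-tiling}
Let $H^0$ be a symmetric nearest neighbor Hamiltonian on a regular Penrose or Ammann--Beenker tiling. Let $H$ be obtained by multiplying its hopping terms by the weights \eqref{eq-penrose}, respectively \eqref{eq-weight}, with $0<\rho\neq1$. Then $H$ satisfies [H1--H2].
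\end{theo}

\begin{rem}
The case $\rho=1$, which includes the plain adjacency operator of the Penrose tiling, is not settled here. The results are upper bounds, and the optimal $\beta$ is not determined. Example~\ref{exam-dimer} shows that aperiodicity and linear repetitivity cannot replace [H2].
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Transport}

\subsection{The Core Argument}

A twisted mirror reflects a fixed fraction of every wave, whatever its energy and whatever the surrounding medium. On the other hand, a wave moving at the largest possible speed has to follow a straight line. By [H2] it meets a twisted mirror and loses part of its amplitude. Repeating this shows that the largest speed is zero. The argument can be made uniform with respect to the speed already known at a smaller scale. The speed then drops by a fixed factor from each scale to the next, which gives a power law.

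\begin{lemma}
\label{lem-trans}
Let $\Pi$ be a $q$-twisted mirror in $B$, and let $B_\pm$ be the two halves of $B\setminus\Pi$. Then $\|1_{B_\pm}e^{-itH_B}1_{B_\mp}\|\leq q$ for all $t\in\R$.
\end{lemma}

\begin{proof}
Since $R$ anticommutes with $\sgn$, the operator $S$ is a self-adjoint involution. Let $P=(1+S)/2$ and $p=\sqrt{1-q^2}$. Unit vectors $\psi_\pm$ supported in $B_\pm$ satisfy $\langle\psi_\pm,S\psi_\pm\rangle=\pm p$, so that $\|P\psi_\pm\|^2=(1\pm p)/2$. As $P$ commutes with $H_B$,
$$
|\langle\psi_+,e^{-itH_B}\psi_-\rangle|\leq\|P\psi_+\|\,\|P\psi_-\|+\|(1-P)\psi_+\|\,\|(1-P)\psi_-\|=\sqrt{1-p^2}=q.\qedhere
$$
\end{proof}

\noindent Twisted mirrors will be recognized by the following criteria. For a homogeneous chain, case (a) is a variant of the conformal defect of Eisler and Peschel \cite{EP12}, whose transmission coefficient is independent of the energy. Local reflection symmetries were used earlier to exclude eigenvalues \cite{HKS95}.

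\begin{lemma}
\label{lem-crit}
Let $R$ preserve $\Gamma\cap B$. Let $H(Rx,Ry)=H(x,y)$ on $\Gamma\cap B$, apart from the exceptions described in one of the following two cases.
\begin{itemize}
\item[(a)] No site lies on $\Pi$. For some set of sites $\Sigma\subset B_+$, the only nonzero entries between $B_+$ and $B_-$ are $H(x,Rx)=1$ with $x\in\Sigma$. Moreover $H(x,x)-H(Rx,Rx)=\lambda>0$ for all $x\in\Sigma$.
\item[(b)] All entries between $B_+$ and $B_-$ vanish. For some $\mu>1$, one has $H(x,y)=\mu H(x,Ry)$ whenever $x\in\Pi$ and $y\in B_+$.
\end{itemize}
Then $\Pi$ is a $q$-twisted mirror in $B$, with $q=2/\sqrt{4+\lambda^2}$ in case (a) and $q=2\mu/(1+\mu^2)$ in case (b).
\end{lemma}

\begin{proof}
By means of $R$, the sites off $\Pi$ span $\ell^2(\Gamma\cap B_+)\otimes\C^2$. On this space $S=1\otimes\left(\begin{smallmatrix}p&q\\q&-p\end{smallmatrix}\right)$ with $p=\sqrt{1-q^2}$. In case (a), $H_B$ has the form $H_+\otimes1+1_\Sigma\otimes\left(\begin{smallmatrix}\lambda/2&1\\1&-\lambda/2\end{smallmatrix}\right)$, and the two matrices are proportional. In case (b), the block of $H_B$ off $\Pi$ has the form $H_+\otimes1$. The block leading from $\Pi$ to the other sites takes its values in $\ell^2(\Gamma\cap B_+)\otimes(\mu,1)$, where $S$ acts as the identity.
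\end{proof}

\subsection{Operator Cutoffs}

Let $A^r=\{x\in\R^d\,;\,\dist(x,A)\leq r\}$.

\begin{defini}
For $L\geq1$, an $L$-cutoff of a set $A$ is an operator $P$ with $1_A\leq P\leq1_{A^L}$. The cost at scale $L$ is
$$
\omega(L)=\sup_A\ \min\big\{\|[H,P]\|\,;\,P\text{ is an $L$-cutoff of }A\big\}.
$$
\end{defini}

\noindent The minimum exists by weak compactness. It is an operator norm version of Voiculescu's condenser modulus \cite{Vo21}. The function $\omega$ is bounded and nonincreasing. It is essential that $P$ need not be a multiplication operator. Theorems~\ref{th-transport} and~\ref{th-spectrum} will be derived from the next estimate.

\begin{proposi}
\label{prop-cost}
Under [H1--H2] there are $\beta\in(0,1)$ and $C$ such that $\omega(L)\leq CL^{-1/\beta}$ for all $L\geq1$.
\end{proposi}

\noindent An $L$-cutoff acts as the identity on the sites of $A$ and as zero outside $A^L$. By [H1], the rows and columns of $[H,P]$ therefore vanish outside $A^{L+1}$, and at every site whose closed unit ball lies in $A$. Consequently, if $P_k$ is an optimal $L$-cutoff of $A^{4kL}$ for $0\leq k<n$, the commutators $[H,P_k]$ have disjoint supports. Averaging the $P_k$ gives $\omega(4nL)\leq\omega(L)/n$, and hence
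\begin{equation}
\label{eq-average}
\omega(KL)\leq8\,\omega(L)/K,\qquad K\geq4 .
\end{equation}

The iteration of Lieb and Robinson \cite{LR72} shows that $L\omega(L)$ plays the role of a speed. The second estimate below matters because its error involves only this speed, although $H-H_B$ is of order one.

\begin{lemma}
\label{lem-LR}
Let $L\geq1$, $D>0$ and $\varepsilon=\exp\big(1+e\,\omega(L)|t|-D/(2L)\big)$. Then $\|(1-1_{A^D})U(t)1_A\|\leq\varepsilon$. If a ball $B$ contains $A^{D+1}$, then $\|(U(t)-e^{-itH_B})1_A\|\leq2\varepsilon$.
\end{lemma}

\begin{proof}
Let $t\geq0$, the other case being identical. Set $n=\lfloor D/(2L)\rfloor$. If $n=0$ then $\varepsilon\geq1$ and there is nothing to prove. Otherwise let $A_k=A^{2kL}$ and $f_k(t)=\|(1-1_{A_k})U(t)1_A\|$. Let $P_k$ be an optimal $L$-cutoff of $A^{2kL+1}$. It is supported in $A_{k+1}$, and $[H,P_k]1_{A_k}=0$. Differentiating $U(t-s)(1-P_k)U(s)1_A$ in $s$ gives
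$$
f_{k+1}(t)\leq\|(1-P_k)U(t)1_A\|\leq\omega(L)\int_0^tf_k(s)\,ds .
$$
Since $f_0\leq1$, the right side for $k=n-1$ is at most $(\omega(L)t)^n/n!\leq e^{e\omega(L)t-n}\leq\varepsilon$. This proves the first claim.

For $P=P_{n-1}$ one has $H_BP=HP$. The derivative of $e^{-i(t-s)H_B}PU(s)1_A$ therefore has norm at most $\omega(L)f_{n-1}(s)$. Hence $\|(PU(t)-e^{-itH_B})1_A\|\leq\varepsilon$. Adding $\|(1-P)U(t)1_A\|\leq\varepsilon$ gives the second claim.
\end{proof}

\subsection{The Renormalized Speed}
\label{ssect-speed}

If $\omega$ vanishes somewhere, Proposition~\ref{prop-cost} is trivial. So let $\omega>0$. Given $L\geq1$ and a large real number $K$, {\em lengths are now measured in the unit $KL$ and times in the unit $K/\omega(L)$}. The symbol $o(1)$ stands for a number, or an operator in norm, tending to zero as $K\to\infty$. The convergence is always uniform in $L$, in the sets and directions involved, and in the time within the stated range. In these units the error of Lemma~\ref{lem-LR} is
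\begin{equation}
\label{eq-tail}
\varepsilon=\exp\big(1+K(e|t|-D/2)\big).
\end{equation}
For $v>0$ let
$$
m(v)=\limsup_{K\to\infty}\ \sup\ \big\|1_{\{\xi\cdot x>a+v\}}\,U(t)\,1_{\{\xi\cdot x\leq a\}}\big\|,
$$
where the supremum runs over $L\geq1$, $|t|\leq1$, $a\in\R$ and unit vectors $\xi$. Replacing $K$ by $\tau K$ shows that, for any fixed $\tau>0$, the same number $m(v)$ is obtained with the separation $v\tau$ and the times $|t|\leq\tau$. The function $m$ is nonincreasing, and it vanishes for $v>2e$ by \eqref{eq-tail}. Let $v_*=\inf\{v>0\,;\,m(v)=0\}$.

\begin{lemma}
\label{lem-cone}
Fix $\tau>0$ and $D>v_*\tau$. Then $1_{A'}U(t)1_A=o(1)$ for $\dist(A,A')\geq D$ and $|t|\leq\tau$.
\end{lemma}

\begin{proof}
Fix $D'\in(v_*\tau,D)$. Partition $\R^d$ into cubes of a fixed size, so small that a cube $Q$ meeting $A$ and a cube $Q'$ meeting $A'$ are more than $D'$ apart. Being convex, they are separated by a slab of width $D'$. Since $m(D'/\tau)=0$, each block $1_{Q'}U(t)1_Q$ is $o(1)$. Blocks at distance $r\geq4e\tau$ have norm at most $e^{1-Kr/4}$ by \eqref{eq-tail}. The sum of the block norms along any row or column is therefore $o(1)$, and the Schur test applies.
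\end{proof}

\begin{proposi}
\label{prop-speed}
Under [H1--H2], $v_*=0$.
\end{proposi}

\begin{proof}
Suppose that $v_*>0$. Within this proof, multiply the unit of length by $v_*$. Then Lemma~\ref{lem-cone} holds for $D>\tau$, and $m(v)>0$ for $v<1$. In \eqref{eq-tail}, $D$ is replaced by $v_*D$. Throughout, $|t|\leq1$.

\smallskip
\noindent (i) {\em There is $r>0$ such that $\|1_{B(y,r)}U(t)1_{B(x,r)}\|\leq q+o(1)$ whenever $|y-x|=1$.}

Write $y=x+\xi$. For large $K$, [H2] applies to the middle third of $[x,y]$. It provides a point $z=x+s_0\xi$ and a twisted mirror $\Pi$ in $B=B(z,\kappa/3)$. Fix $\tau>0$ with $2\tau+5e\tau/v_*<\kappa/3$, and then $r>0$ with $3r+9r^2<(\kappa\tau)^2$. Set $s_\pm=s_0\pm\tau$ and
\begin{align*}
Z_+&=B(x,s_++2r)\cap B(y,1-s_++2r),\\
Z_-&=B(x,s_-+3r)\cap B(y,1-s_-+3r).
\end{align*}
By Lemma~\ref{lem-cone}, used forward from $x$ and backward from $y$, the projection $1_{Z_+}$ can be inserted at time $s_+t$ with an error $o(1)$. By the same lemma, used forward from $x$ and backward from $Z_+$, the projection $1_{Z_-}$ can then be inserted at time $s_-t$. Hence
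$$
\|1_{B(y,r)}U(t)1_{B(x,r)}\|\leq\|1_{Z_+}U(2\tau t)1_{Z_-}\|+o(1).
$$
For $u\in Z_\pm$ and $s=s_\pm$,
$$
|u-(x+s\xi)|^2=(1-s)|u-x|^2+s|u-y|^2-s(1-s)\leq3r+9r^2<(\kappa\tau)^2 .
$$
The points $z\pm\tau\xi$ lie on opposite sides of $\Pi$, at distance at least $\kappa\tau$ from it. So $Z_+$ and $Z_-$ lie on opposite sides of $\Pi$, inside $B(z,2\tau)$. Lemma~\ref{lem-LR}, with $D=5e\tau/v_*$, allows $U(2\tau t)$ to be replaced by the evolution of $H_B$, up to $o(1)$. Lemma~\ref{lem-trans} now gives (i).

\smallskip
\noindent (ii) {\em Let $q_1=(1+q)/2$. There is $\delta\in(0,\frac14)$ such that $T=1_{A'}U(t)1_A$ has norm at most $q_1+o(1)$ whenever $A\subset\{|\xi\cdot x-a|\leq\delta\}$ and $A'\subset\{|\xi\cdot x-a-1|\leq\delta\}$.}

Partition $\xi^\perp$ into cubes of side $3\sqrt\delta$, and $\R^d$ into the columns over them. Then $T$ is a block matrix indexed by $\Z^{d-1}$. Let $T_h$ be its $h$-th diagonal, so that $\|T_h\|\leq1$. If $|h|_\infty\geq2$, the blocks of $T_h$ connect sets whose squared distance is at least $(1-2\delta)^2+9\delta>1$. Lemma~\ref{lem-cone} and \eqref{eq-tail} give $\sum_{|h|_\infty\geq2}\|T_h\|=o(1)$.

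Choose $n$ with $3^dd/n<(1-q)/2$, and then $\delta$ with $3n\sqrt{d\delta}+\delta<r$. Group the cubes into boxes with $n$ cubes on a side, and delete the blocks of $T$ which connect different boxes. By (i), the resulting block diagonal operator has norm at most $q+o(1)$. Its average over the $n^{d-1}$ translates of the grouping is $\sum_h\prod_i(1-|h_i|/n)_+\,T_h$. This differs from $T$ by at most $3^dd/n+o(1)$, which proves (ii).

\smallskip
\noindent (iii) Choose an integer $J$ with $\vartheta=e(J+1)q_1^{J-1}<1$, and let $\eta=\delta/(2J)$. Let $E_{k,j}$ be the projection onto $\{\xi\cdot x\leq a+k(1+\eta)-j\delta\}$, and let $F_{k,j}=E_{k,j}-E_{k,j+1}$. The index $j$ measures the delay behind a front moving at speed $1+\eta$. By Lemma~\ref{lem-cone} and by (ii),
$$
(1-E_{k+1,j})U(t)E_{k,j}=o(1),\qquad\|F_{k+1,j}U(t)F_{k,j}\|\leq q_1+o(1).
$$
Fix an integer $M\geq1$ and let $N=JM$. The first relation says that the delay cannot decrease. Hence
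$$
(1-E_{N,M})U(t)^NE_{0,0}=\sum_{0\leq j_0\leq\dots\leq j_N<M}F_{N,j_N}U(t)\cdots F_{1,j_1}U(t)F_{0,j_0}+o(1).
$$
The sum has at most $\binom{N+M}{M}\leq(e(J+1))^M$ terms. In each of them at least $N-M$ steps leave the delay unchanged. So the left side has norm at most $\vartheta^M+o(1)$. It connects two half spaces at distance $N(1+\eta)-M\delta=N(1-\eta)$, in an arbitrary time of modulus at most $N$. Therefore $m(1-\eta)\leq\vartheta^M$. Since $M$ is arbitrary, $m(1-\eta)=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{th-transport}}

The first step converts slow propagation back into a cheap cutoff.

\begin{proof}[Proof of Proposition~\ref{prop-cost}]
Neighborhoods are still measured in the unit $KL$. Given a set $A$, let $t_0=16K/\omega(L)$, which is $16$ units of time, and let
$$
M=\frac1{t_0}\int_0^{t_0}e^{itH}\,1_{A^2}\,e^{-itH}\,dt .
$$
Then $0\leq M\leq1$. Moreover $it_0[H,M]$ is a difference of two projections, so $\|[H,M]\|\leq\omega(L)/(16K)$. Proposition~\ref{prop-speed} and Lemma~\ref{lem-cone} give
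\begin{equation}
\label{eq-almost}
(1-M)1_{A^{3/2}}=o(1),\qquad M(1-1_{A^{5/2}})=o(1).
\end{equation}
Thus $M$ is almost a cutoff. To make it an exact one, let $P_1$ and $P_2$ be optimal $KL$-cutoffs of $A$ and of $A^3$, and set
$$
M'=1-(1-P_1)(1-M)(1-P_1),\qquad P=P_2M'P_2 .
$$
Then $1_A\leq P\leq1_{A^4}$. By \eqref{eq-average}, $\|[H,P_i]\|\leq8\omega(L)/K$.

The commutator $[H,P_1]$ is supported in $A^{3/2}$, and in the expansion of $[H,M']$ it stands next to $1-M$. The commutator $[H,P_2]$ is supported outside $A^{5/2}$, and in the expansion of $[H,P]$ it stands next to $M'$. Furthermore $M'(1-1_{A^{5/2}})=(1-P_1)M(1-1_{A^{5/2}})$. So \eqref{eq-almost} yields
$$
\|[H,P]\|\leq\Big(\frac1{16}+o(1)\Big)\frac{\omega(L)}{K}.
$$
Fix $K$, independently of $L$ and $A$, such that the bracket is at most $1/8$. With $K_1=4K$ this reads
$$
\omega(K_1L)\leq\frac{\omega(L)}{2K_1},\qquad L\geq1 .
$$
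Iteration and monotonicity give the claim, with $1/\beta=1+\log2/\log K_1$.
\end{proof}

\noindent From now on the original units are used again. Let $L=\langle t\rangle^\beta$. Then $\omega(L)|t|$ is bounded, and Lemma~\ref{lem-LR} gives the first inequality of Theorem~\ref{th-transport}. For the second one, decompose $\R^d$ into the slabs on which $\lfloor x_j/L\rfloor$ is constant. By the first inequality, the $h$-th block diagonal $U_h$ of $U(t)$ has norm $O(e^{-|h|/2})$. Hence $[\lfloor X_j/L\rfloor,U(t)]=\sum_hhU_h$ is bounded uniformly in $t$. Since $\|X_j-L\lfloor X_j/L\rfloor\|\leq L$, it follows that $\|[X_j,U(t)]\|=O(L)$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{th-spectrum}}

Approximate eigenfunctions are localized as in \cite{AMS90,BT25}, now with operator cutoffs. Partition $\R^d$ into cubes of side $\ell=L/(8\sqrt d)\geq1$, and color them periodically with $6^d$ colors. For cubes $Q$ of one color the sets $Q^{2\ell}$ are disjoint. Let $P_Q$ be an optimal $\ell$-cutoff of $Q$, so that $[H,P_Q]$ is supported in $Q^{2\ell}$.

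Let $E\in\sigma(H)$, and let $\psi$ be a unit vector with $\|(H-E)\psi\|\leq\ell^{-1/\beta}$. Some color carries at least the fraction $6^{-d}$ of $\|\psi\|^2$. Summing over the cubes of this color gives
$$
\sum_Q\|P_Q\psi\|^2\geq6^{-d},\qquad\sum_Q\|(H-E)P_Q\psi\|^2\leq\big(\omega(\ell)+\ell^{-1/\beta}\big)^2 .
$$
By Proposition~\ref{prop-cost}, some $u=P_Q\psi\neq0$ satisfies $\|(H-E)u\|\leq CL^{-1/\beta}\|u\|$. This proves (i).

The vector $Hu$ depends only on the patch of radius $L$ around the center of $Q$. If this patch occurs in $H'$, then $\dist(E,\sigma(H'))\leq CL^{-1/\beta}$. Conversely, $[H,P_Q]$ also depends only on that patch. If every patch of $H'$ occurs in $H$, the cutoffs can be copied to $H'$ at the same cost, and the argument applies with $H$ and $H'$ exchanged. This proves (ii). \hfill$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quasicrystals}

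\noindent Assumption [H1] is evident for all the models, so only [H2] has to be checked. Below, the given segment has length $\ell$, which is large, and unit direction $\xi$. The letters $c,C$ denote positive constants independent of the segment.

\subsection{Proof of Theorem~\ref{th-lattice}}

Let $\|s\|_\T=\dist(s,\Z)$. Bounded partial quotients have two standard consequences.
\begin{itemize}
\item[(D1)] $\|n\alpha\|_\T\geq c/|n|$ for every integer $n\neq0$.
\item[(D2)] For every $s\in\R$, any $N$ consecutive integers include an $n$ with $\|s+n\alpha\|_\T\leq C/N$.
\end{itemize}

\begin{lemma}
The statements of Theorem~\ref{th-lattice} about the operators \eqref{eq-potential} hold.
\end{lemma}

\begin{proof}
Choose $j$ with $|\xi_j|\geq d^{-1/2}$. By (D2), the segment meets a hyperplane $\Pi=\{x_j=n\}$, $n\in\Z+\frac12$, such that $\theta_j+\alpha n\equiv\epsilon\pmod1$ with $|\epsilon|\leq C/\ell$. On the layer $x_j=n+k$, where $k\in\Z+\frac12$, the two letters depending on $x_j$ are $\chi(\epsilon+k\alpha)$ and $\chi(\epsilon+\frac12+k\alpha)$.

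The function $\chi$ is even away from its jumps $\pm\alpha/2$. The distances from $k\alpha$ and from $\frac12+k\alpha$ to these jumps are $\|h\alpha\|_\T$ and $\|h\alpha+\frac12\|_\T$, with $h=k\mp\frac12\in\Z$. The second distance equals $\frac12$ for $h=0$, and it is always at least $\frac12\|2h\alpha\|_\T$. Let $|k|\leq\kappa\ell$ with $\kappa$ small. By (D1), all these distances exceed $|\epsilon|$, except the first one for $h=0$. So both letters are invariant under $k\mapsto-k$, with the single exception $\chi(\epsilon+\frac\alpha2)\neq\chi(\epsilon-\frac\alpha2)$. After orienting $\Pi$, this is case (a) of Lemma~\ref{lem-crit}, with $|\lambda|$ in place of $\lambda$. Hence [H2] holds.

The letters at $|x_j|\leq L$ are determined by the position of $\theta_j$ among the points $(h+\frac12)\alpha$ and $(h+\frac12)\alpha+\frac12$ of the circle, where $|h|\leq L+1$. By (D1) these points are $c/L$ apart. Passing to a convergent with denominator $N$ moves them by $O(L/N^2)$. If $L$ is a small enough fixed multiple of $N$, their cyclic order is unchanged and all the arcs between them are longer than $1/N$. Both rotations then visit every arc. So $H$ and $H^{(N)}$ have the same patches of radius comparable to $N$, and Theorem~\ref{th-spectrum} applies.
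\end{proof}

\noindent The next proof uses two facts about a finite reflection group \cite[Ch.~1]{Hu90}. The normals to the faces of a chamber span the same space as the normals to all the reflecting hyperplanes. A chamber and its reflection in a face are separated by no reflecting hyperplane other than that of the face.

\begin{lemma}
The operators \eqref{eq-network} with $0<\rho\neq1$ satisfy [H2].
\end{lemma}

\begin{proof}
Reflections in walls preserve $\Gamma$ and permute the walls. No bond has its endpoints strictly on opposite sides of a wall. Let $\Phi(x)=\theta+\alpha x$. The {\em offset} of the wall $\Pi=\{a\cdot x=n\}$ is $\|a\cdot\theta+\alpha n\|_\T$. Its {\em partner} $\Pi'$ is the parallel wall closest to $\Phi(\Pi)$. By (D2), the middle third of the segment meets, at a point $z_0$, a wall of offset at most $C/\ell$ whose normal $a_0\in\Rr$ satisfies $|a_0\cdot\xi|\geq c$.

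\smallskip
\noindent (i) Let $D$ be a large constant. For $1\leq k\leq|\Rr|+1$, let $\Ff_k$ be the family of walls with offset at most $D^k/\ell$ and distance at most $D^k\kappa\ell$ from $z_0$. These families are nonempty and increasing. If $\kappa$ is small in terms of $D$, then by (D1) they contain at most one wall in each direction. Hence $\Ff_k=\Ff_{k+1}=:\Ff$ for some $k$.

Let $\Pi_1,\Pi_2\in\Ff$, and let $R_1,R_1'$ be the reflections in $\Pi_1,\Pi_1'$. The hyperplane $\Phi(R_1\Pi_2)$ is the reflection of $\Phi(\Pi_2)$ in $\Phi(\Pi_1)$. So it lies within $CD^k/\ell$ of the wall $R_1'\Pi_2'$. Also $R_1\Pi_2$ lies within $3D^k\kappa\ell$ of $z_0$. Thus $R_1\Pi_2\in\Ff_{k+1}=\Ff$, and its partner is $R_1'\Pi_2'$.

The group generated by the reflections in the walls of $\Ff$ therefore permutes $\Ff$. A translation in this group preserves each wall of $\Ff$, and its vector lies in the span of their normals. So it is trivial. Hence the group is finite and has a fixed point $o$, which lies on all walls of $\Ff$. In the same way, the partners have a common point $o'$. Let $w=\Phi(o)-o'$. If $\{b\cdot x=n\}\in\Ff$ has partner $\{b\cdot x=n'\}$, then
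\begin{equation}
\label{eq-offset}
b\cdot w=b\cdot\theta+\alpha n-n'\neq0 .
\end{equation}
So $w$ lies in an open chamber of the linear reflection group of $\Ff$. The normals to its faces span a space containing $a_0$. As there are finitely many possible chambers, one face has a normal $a\in\Rr$ with $|a\cdot\xi|\geq c$. The corresponding wall $\Pi\in\Ff$ meets the segment at a point $z$ with $|z-z_0|\leq CD^k\kappa\ell$. For large $D$, the ball $B=B(z,\kappa\ell)$ lies within $D^{k+1}\kappa\ell$ of $z_0$.

\smallskip
\noindent (ii) Let $R,R'$ be the reflections in $\Pi,\Pi'$, let $r$ be their linear part, and let $\widetilde\Phi=R'\Phi R$. Then $N(Rx,Ry)$ counts the walls separating $\widetilde\Phi(x)$ from $\widetilde\Phi(y)$. The difference $\widetilde\Phi-\Phi$ is the constant vector $rw-w$, of length at most $CD^k/\ell$.

Suppose that a wall with normal $b$ separates $\Phi(x)$ from $\widetilde\Phi(x)$, where $x\in\Gamma\cap B$. Then the parallel wall through $x$ belongs to $\Ff_{k+1}=\Ff$, and the separating wall is its partner. By \eqref{eq-offset}, $b\cdot w$ and $b\cdot rw$ have opposite signs. This forces $b=a$ and $x\in\Pi$. Conversely, $\Pi'$ does separate $\Phi(x)$ from $\widetilde\Phi(x)$ when $x\in\Pi$.

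So $N(Rx,Ry)=N(x,y)$ for every bond in $B$, unless exactly one endpoint lies on $\Pi$. If $x\in\Pi$ and $y\notin\Pi$, then $N(x,y)-N(x,Ry)=\pm1$. The sign depends only on the side of $y$, because $a\cdot\Phi(y)=a\cdot\Phi(x)\pm\alpha$. This is case (b) of Lemma~\ref{lem-crit}, with $\mu=\max\{\rho,\rho^{-1}\}$.
\end{proof}

\subsection{The Two Tilings: a Reminder}
\label{ssect-tilings}

The following description is the usual cut and project construction, written on a torus; see \cite{dB81} and \cite[Ch.~7]{BG13}. Let $x\mapsto x^*$ be a Galois automorphism of $\Z[\zeta]$, let $\Lambda\subset\Z[\zeta]$ be an ideal, and let $\T^4=\C^2/\{(x,x^*)\,;\,x\in\Lambda\}$. The data are as follows.

\begin{itemize}
\item {\em Ammann--Beenker.} Here $\zeta=e^{i\pi/4}$, $\zeta^*=\zeta^3$, $\Lambda=\Z[\zeta]$ and $\varphi=1+\sqrt2$. There is one polygon $W_0$, the regular octagon centered at $0$ with unit sides parallel to the $\zeta^j$.
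\item {\em Penrose.} Here $\zeta=e^{2\pi i/5}$, $\zeta^*=\zeta^2$, $\Lambda=(1-\zeta)\Z[\zeta]$ and $\varphi=(1+\sqrt5)/2$. If $V$ is the pentagon with vertices $\zeta^j$, the polygons $W_1,\dots,W_4$ are $-V,\varphi V,-\varphi V,V$.
\end{itemize}

\noindent The polygon $W_a$ is placed in $\T^4$ as $(a,a)+\{0\}\times W_a$, and $(a,a)$ is called its {\em center}. These sets are disjoint and embedded. Let $\Ww$ be their union. The tiling with parameter $\theta\in\T^4$ has the vertex set $\Gamma_\theta=\{x\in\C\,;\,\theta+(x,0)\in\Ww\}$. Its edges join vertices differing by some $\pm\zeta^j$. The internal coordinate of a vertex is defined by $\theta+(x,0)=(a,a)+(0,x^\perp)$ with $x^\perp\in W_a$.

The point group $G$ is generated by $(z,y)\mapsto\pm(\zeta z,\zeta^*y)$ and $(z,y)\mapsto(\bar z,\bar y)$. It preserves $\Ww$, so that $\Gamma_{g\theta}=g\Gamma_\theta$. A reflection $g\in G$ fixes a plane $F_g=\R u_g\times\R u_g^*$ with $u_g\in\Z[\zeta]$. The reflections are of two kinds, whose axes alternate in each factor of $\C^2$. A two-dimensional torus $T_g\subset\T^4$ is attached to each of them.

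\begin{itemize}
\item {\em Mirrors} have $u_g=(1+\zeta)\zeta^j$ in the Ammann--Beenker case and $u_g=\zeta^j$ in the Penrose case. The torus $T_g$ is the image of $F_g$.
\item {\em Worms} are the other reflections. In the Penrose case $T_g$ is the image of $F_g$. In the Ammann--Beenker case $u_g=\zeta^j$, and $T_g$ is the image of $\frac12(iu_g,(iu_g)^*)+F_g$.
\end{itemize}

\noindent Each $g$ fixes $T_g$ pointwise, and $G$ permutes these tori. The parameter $\theta$ and its tiling are called {\em regular} if $\theta+\C\times\{0\}$ meets none of them. For a mirror $g$, let $\sigma_g(x)=\sgn\im(x^\perp/u_g^*)$. The weight of an edge $(x,y)$ is
\begin{equation}
\label{eq-weight}
\prod_{g\text{ mirror}}\rho^{\,(\sigma_g(x)-\sigma_g(y))\,\sgn\im((y-x)/u_g)} .
\end{equation}
For the Penrose tiling this is \eqref{eq-penrose}. Since $G$ permutes the pairs $\pm(u_g,u_g^*)$, the operators $H_\theta$ of Theorem~\ref{th-tiling} satisfy $H_{g\theta}(gx,gy)=H_\theta(x,y)$ for all $g\in G$.

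\begin{lemma}
\label{lem-tori}
(i) Each center lies on every mirror torus and on no worm torus.

(ii) Each side of a polygon of $\Ww$ lies in $T_g+(z,0)$, for some worm $g$ and some $|z|\leq1$.

(iii) The automorphism $\Psi(z,y)=(\varphi z,\varphi^*y)$ of $\T^4$ maps each $T_g$ onto itself.
\end{lemma}

\begin{proof}
The center $0$ lies in every $F_g$. The Penrose centers lie in $\R\times\R$ and are fixed by the rotation $\zeta$. So the centers lie on all mirror tori. For the rest of (i) and for (ii), it suffices by symmetry to consider one worm.

In the Ammann--Beenker case take $u_g=1$. Then $T_g$ is given by
$$
(\im z,\im y)=\big(\tfrac12+k+\tfrac l{\sqrt2},\,-\tfrac12-k+\tfrac l{\sqrt2}\big),\qquad k,l\in\Z .
$$
This excludes $0$. For $k=-1$ and $l=1$ the second entry is $(1+\sqrt2)/2$, the height of the top side of $W_0$.

In the Penrose case take $u_g$ imaginary. Then $T_g$ consists of the points for which $(\re z,\re y)$ lies in the lattice generated by $(b_1,b_2)$ and $(b_2,b_1)$, where $b_1=(3-\varphi)/2$ and $b_2=1+\varphi/2$. The diagonal points of this lattice are the multiples of $(\frac52,\frac52)$, which excludes the centers. On the vertical sides of the first two polygons, $(\re z,\re y)$ equals $(1,b_2)$ and $(2,b_1)$. This proves (i) and (ii).

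As $\varphi$ is a real unit, $\Psi$ is an automorphism preserving each $F_g$. For the Ammann--Beenker worms it remains to note that $(\varphi-1)i/2=\zeta-1/\sqrt2$, where $\zeta\in\Lambda$ and both $1/\sqrt2$ and its conjugate are real.
\end{proof}

\subsection{Proof of Theorem~\ref{th-tiling}}

\begin{lemma}
\label{lem-cross}
There are $\kappa>0$ and $\ell_0$ with the following property. Let $\theta$ be regular, $|\xi|=1$ and $\ell\geq\ell_0$. Then there are $s\in[0,\ell]$, a mirror $g$, a point $p\in T_g$ and $y\in i\R u_g^*\setminus\{0\}$ such that
\begin{itemize}
\item[(a)] $\theta+(s\xi,0)=p+(0,y)$, and the angle between $\xi$ and $\R u_g$ has sine at least $\kappa$;
\item[(b)] if $|z|\leq\kappa\ell$, $\nu\in[-1,1]$ and $p+(z,\nu y)\in T_h$, then $h=g$, $\nu=0$ and $z\in\R u_g$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Fix any $\theta_0\in\T^4$ and a unit vector $\xi_0$. Let $Z$ be the closure of $\{\theta_0+(s\xi_0,0)\,;\,s\geq1\}$. It is a coset of a subtorus, and it is invariant under the flow in direction $(\xi_0,0)$. Take a mirror $g$ with $u_g$ not parallel to $\xi_0$. The quotient $\T^4/T_g$ is $\R^2$ modulo the lattice of pairs $(\im(x/u_g),\im(x^*/u_g^*))$, $x\in\Lambda$. The Galois automorphism commutes with complex conjugation, so the second entry vanishes only if the first does. Hence the flow is minimal on this quotient, and $Z$ contains a point $p_0\in T_g$.

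Consider the reflections $h$ with $p_0\in T_h$. They fix $p_0$, so their set is stable under conjugation by its members. Their internal axes $\R u_h^*$ are therefore equally spaced. Since one of them is a mirror, either all are mirrors, or mirrors and worms alternate. In both cases, every sector cut out by these axes is bounded by a mirror axis.

Suppose that one of these mirrors $h$ has $u_h$ parallel to $\xi_0$. The flow is minimal on $T_h$, because $x^*\neq0$ for $x\neq0$. Then $Z$ contains $T_h$, hence a center, and $p_0$ is replaced by this center. By Lemma~\ref{lem-tori}(i), every sector is now bounded by two distinct mirror axes. In all cases, {\em every sector at $p_0\in Z$ is bounded by the axis of a mirror whose physical direction is not parallel to $\xi_0$}.

\smallskip
\noindent (ii) Choose $r>0$ such that, within distance $r$ of $p_0$, each $T_h$ is either absent or equal to $p_0+F_h$. Let $r'>0$ be much smaller than $r$. There is $s_0\geq1$ such that, for all $(\theta,\xi)$ near $(\theta_0,\xi_0)$,
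$$
\theta+(s_0\xi,0)=p_0+(z_0,y_0),\qquad|z_0|,|y_0|<r' .
$$
If $\theta$ is regular, $y_0$ lies in an open sector. Let $g$ be the mirror which (i) provides for this sector. Changing $s_0$ by $O(r')$ brings $z_0$ onto $\R u_g$. Write $y_0=y_1+y$ with $y_1\in\R u_g^*$ and $y\in i\R u_g^*$, and let $p=p_0+(z_0,y_1)\in T_g$. The segment from $y_1+y$ to $y_1-y$ meets no axis other than $\R u_g^*$. Hence (b) holds for $|z|\leq r/2$.

Finitely many such neighborhoods cover the compact set of pairs $(\theta_0,\xi_0)$. This proves the lemma for one value $\ell=\ell_0$ and some $\kappa>0$.

\smallskip
\noindent (iii) By Lemma~\ref{lem-tori}(iii), $\Psi^{-k}\theta$ is regular. Apply (ii) to it and map the result by $\Psi^k$. Directions are preserved, and physical lengths are multiplied by $\varphi^k$. This gives the lemma for $\ell=\varphi^k\ell_0$, and for all $\ell\geq\ell_0$ after dividing $\kappa$ by $\varphi$.
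\end{proof}

\noindent Now let a segment of length $\ell$ be given, and apply Lemma~\ref{lem-cross} at its starting point. After a translation, the point found on the segment is the origin and $\theta=p+(0,y)$. Then $g\theta=p-(0,y)$. Let $\Pi=\R u_g$.

For $|x|\leq\kappa\ell-1$, consider the path $p+(x,\nu y)$, $\nu\in[-1,1]$. By (b) and Lemma~\ref{lem-tori}(ii), it meets no side of a polygon. So it lies either inside one polygon or outside $\Ww$. Thus $\Gamma_\theta$ and $\Gamma_{g\theta}=g\Gamma_\theta$ coincide in this disc. For large $\ell$, the operator $H^0$ is therefore $g$-invariant on $B=B(0,\kappa\ell/2)$. No edge in $B$ crosses $\Pi$. Indeed, no edge is perpendicular to $\Pi$, so a crossing edge would cross its own mirror image.

By Lemma~\ref{lem-tori}(i), the sign $\sigma_h(x)$ of a vertex can change along the path only at a point of $T_h$. By (b), this requires $h=g$ and $x\in\Pi$. Conversely, if the vertex $x$ lies on $\Pi$, then $p+(x,0)$ is fixed by $g$, so it lies on the $g$-axis of its polygon. Hence $\sigma_g(x)$ takes the same value $\sigma=\sgn\im(y/u_g^*)$ at all such vertices of $\Gamma_\theta$, and the value $-\sigma$ in $\Gamma_{g\theta}$.

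It follows that $H_\theta(x,x')$ and $H_{g\theta}(x,x')=H_\theta(gx,gx')$ agree in $B$, except on the edges with exactly one endpoint $x$ on $\Pi$. For these, \eqref{eq-weight} gives
$$
H_\theta(x,x')=\rho^{\,2\sigma\,\sgn\im(x'/u_g)}\,H_\theta(x,gx').
$$
This is case (b) of Lemma~\ref{lem-crit}, with $\mu=\max\{\rho^2,\rho^{-2}\}$. Hence [H2] holds. \hfill$\Box$

\begin{exam}[{\bf Aperiodicity is not enough}]
\label{exam-dimer}
Take the Fibonacci potential on $\Z$ with values $0$ and $\lambda$, where $0<\lambda<2$, and write each letter twice. The resulting potential is aperiodic and linearly repetitive. At energy $0$, the transfer matrix of one dimer is $-1$ and that of the other is elliptic or equal to $-1$. At such a critical energy, the deterministic estimate of Jitomirskaya, Schulz-Baldes and Stolz \cite{JSS03} bounds the time averaged $p$-th moment from below by a multiple of $t^{p-1}$. Letting $p\to\infty$ shows that the conclusion of Theorem~\ref{th-transport} fails for every $\beta<1$. Separable sums of this operator give the same failure on $\Z^d$.
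\end{exam}

\begin{thebibliography}{99}

\bibitem{AK98} J.~Asch, A.~Knauf, {\em Motion in periodic potentials}, Nonlinearity {\bf 11} (1998), 175--200.

\bibitem{AMS90} J.~Avron, P.~van Mouche, B.~Simon, {\em On the measure of the spectrum for the almost Mathieu operator}, Comm. Math. Phys. {\bf 132} (1990), 103--118.

\bibitem{BG13} M.~Baake, U.~Grimm, {\em Aperiodic Order, Vol.~1}, Cambridge University Press, 2013.

\bibitem{BB16} S.~Beckus, J.~Bellissard, {\em Continuity of the spectrum of a field of self-adjoint operators}, Ann. Henri Poincar\'e {\bf 17} (2016), 3425--3442.

\bibitem{BBC19} S.~Beckus, J.~Bellissard, H.~Cornean, {\em H\"older continuity of the spectra for aperiodic Hamiltonians}, Ann. Henri Poincar\'e {\bf 20} (2019), 3603--3631.

\bibitem{BBT25} S.~Beckus, J.~Bellissard, Y.~Thomas, {\em Spectral regularity and defects for the Kohmoto model} (2025). See also S.~Beckus, {\em The butterflies' effects}, arXiv:2605.27150.

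\bibitem{BT25} S.~Beckus, A.~Takase, {\em Spectral estimates of dynamically-defined and amenable operator families}, J. Spectr. Theory {\bf 15} (2025), 563--610.

\bibitem{dB81} N.~G.~de Bruijn, {\em Algebraic theory of Penrose's non-periodic tilings of the plane I, II}, Indag. Math. {\bf 43} (1981), 39--66.

\bibitem{DGLQ15} D.~Damanik, A.~Gorodetski, Q.-H.~Liu, Y.-H.~Qu, {\em Transport exponents of Sturmian Hamiltonians}, J. Funct. Anal. {\bf 269} (2015), 1404--1440.

\bibitem{DGY16} D.~Damanik, A.~Gorodetski, W.~Yessen, {\em The Fibonacci Hamiltonian}, Invent. Math. {\bf 206} (2016), 629--692.

\bibitem{DLLY16} D.~Damanik, M.~Lemm, M.~Lukic, W.~Yessen, {\em On anomalous Lieb--Robinson bounds for the Fibonacci XY chain}, J. Spectr. Theory {\bf 6} (2016), 601--628.

\bibitem{DT07} D.~Damanik, S.~Tcheremchantsev, {\em Upper bounds in quantum dynamics}, J. Amer. Math. Soc. {\bf 20} (2007), 799--827.

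\bibitem{EP12} V.~Eisler, I.~Peschel, {\em On entanglement evolution across defects in critical chains}, EPL {\bf 99} (2012), 20001.

\bibitem{HMT24} P.~Hege, M.~Moscolari, S.~Teufel, {\em Computing the spectrum and pseudospectrum of infinite-volume operators from local patches}, arXiv:2403.19055.

\bibitem{HKS95} A.~Hof, O.~Knill, B.~Simon, {\em Singular continuous spectrum for palindromic Schr\"odinger operators}, Comm. Math. Phys. {\bf 174} (1995), 149--159.

\bibitem{Hu90} J.~E.~Humphreys, {\em Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.

\bibitem{JSS03} S.~Jitomirskaya, H.~Schulz-Baldes, G.~Stolz, {\em Delocalization in random polymer models}, Comm. Math. Phys. {\bf 233} (2003), 27--48.

\bibitem{KLSS17} Y.~Karpeshina, Y.-R.~Lee, R.~Shterenberg, G.~Stolz, {\em Ballistic transport for the Schr\"odinger operator with limit-periodic or quasi-periodic potential in dimension two}, Comm. Math. Phys. {\bf 354} (2017), 85--113.

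\bibitem{LR72} E.~H.~Lieb, D.~W.~Robinson, {\em The finite group velocity of quantum spin systems}, Comm. Math. Phys. {\bf 28} (1972), 251--257.

\bibitem{PSB92} B.~Passaro, C.~Sire, V.~G.~Benza, {\em Anomalous diffusion and conductivity in octagonal tiling models}, Phys. Rev. B {\bf 46} (1992), 13751.

\bibitem{SB98} H.~Schulz-Baldes, J.~Bellissard, {\em Anomalous transport: a mathematical framework}, Rev. Math. Phys. {\bf 10} (1998), 1--46.

\bibitem{Vo21} D.-V.~Voiculescu, {\em The condenser quasicentral modulus}, arXiv:2109.07633.

\end{thebibliography}

\end{document}
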